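# Every Z-pinch is nonlinearly unstable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bian, Guo and Tice proved that a Z-pinch surrounded by vacuum is linearly unstable in ideal compressible MHD, and that the linearized problem is ill-posed when the pressure falls steeply at the edge. We prove both statements for the full nonlinear free boundary problem. For every $C^1$ Z-pinch and every axial wave number $k$, we construct an exact solution that leaves the equilibrium along the principal sausage mode. We assume no analyticity, no rate of vanishing of the density, and no bound on the linear growth rates. For steep edges the construction is uniform in $k$, which gives nonlinear Hadamard ill-posedness.

## 1. Introduction

### 1.1 The model

A plasma lies inside a cylinder of radius $r_w$, with $z\in\mathbb R/2\pi\mathbb Z$, and is separated from the wall by vacuum. Its density $\varrho$, velocity $u$ and magnetic field $H$ satisfy

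$$
\begin{gathered}
\varrho_t+\operatorname{div}(\varrho u)=0,\qquad H_t=\operatorname{curl}(u\times H),\qquad \operatorname{div}H=0,\\
\varrho(u_t+u\cdot\nabla u)+\nabla(A\varrho^\gamma)=(\operatorname{curl}H)\times H,
\end{gathered}\tag{1.1}
$$

where $A>0$ and $\gamma>1$. The vacuum field $\hat H$ is divergence free, curl free and tangent to the wall. The interface moves with $u$, both fields are tangent to it, and $A\varrho^\gamma+\frac12|H|^2=\frac12|\hat H|^2$ on it. A *classical solution* has a smooth interface, and its fields are $C^1$ inside the plasma and continuous up to the interface.

**Definition.** A *Z-pinch* is a pair $p,B\in C[0,r_0]\cap C^1[0,r_0)$, with $r_0<r_w$, such that

$$B(0)=0,\qquad p'=-B(rB)'/r,\qquad p>0\text{ on }[0,r_0),\qquad p(r_0)=0,$$

and $p'\le0$ on $[r_1,r_0)$ for some $r_1\in(0,r_0)$. We put $\rho=(p/A)^{1/\gamma}$.

The corresponding equilibrium is $\varrho=\rho$, $u=0$, $H=Be_\theta$, $\hat H=r_0B(r_0)r^{-1}e_\theta$. The class contains the admissible equilibria of [1], which in addition have $p\in C^{2,1}$, $B\in C^{1,1}$ and $p/p'\to0$ at $r_0$.

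### 1.2 Previous results

Linear stability criteria for pinches are classical in physics; see Kadomtsev [6]. For perturbations proportional to $e^{i(m\theta+kz)}$, Bian, Guo and Tice [1] proved the following linear results.

- There is a growing sausage mode ($m=0$) for every $k\neq0$. There are growing modes with $m\ne0$ if $2rp'+m^2B^2<0$ somewhere.
- The growth rates are bounded if $|p'|\le C\rho$ near $r_0$.
- They are unbounded if $p=C(r_0-r)^\beta$ near $r_0$ with $1\le\beta<\gamma/(\gamma-1)$.

The usual passage to nonlinear instability needs a local existence theory. The theory of Secchi and Trakhinin [7] requires a density bounded away from zero and non-collinear fields at the interface, and both conditions fail here. The invariant manifold theorems of Shatah and Zeng [8] require energy estimates.

The best nonlinear result I know is due to Bian [2]. She shows that linear instability implies nonlinear instability in spaces of analytic functions, and applies this to $\theta$-pinches and Z-pinches. Her general theorem assumes an analytic equilibrium, a finite spectral abscissa, an eigenvalue whose real part exceeds half that abscissa, and resolvent bounds in analytic norms (possibly weighted at a boundary).

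### 1.3 New results

We label the magnetic surfaces by their equilibrium radius $r\in[0,r_0]$. Given functions $\phi,\psi,w$ of $(t,r,z)$, put

$$R=re^\phi,\qquad N=(1+\psi)e^{-2\phi},\qquad D=\partial_t+w\partial_z .$$

At the point with height $z$ and cylindrical radius $R(t,r,z)$, set

$$\varrho=\rho N,\qquad u=(DR)e_r+we_z,\qquad H=\frac{rB(1+\psi)}{R}e_\theta. \tag{1.2}$$

The total current is held fixed, so $\hat H$ is the equilibrium vacuum field, taken on the moving vacuum region. We measure the distance from equilibrium by

$$\mathcal N_l(t)=\sum_{i+j\le l}\ \sup_{r,z}\big|\partial_t^i\partial_z^j(\phi,\,r\phi_r,\,\psi,\,w)\big| .$$

Let $\mu_k>0$ be the largest linear growth rate of a sausage mode with wave number $k$; it is constructed in Lemma 5.

**Theorem 1 (nonlinear instability).** *For every Z-pinch and every integer $k\ge1$ there are $\varepsilon>0$ and a classical solution of the form (1.2), defined for all $t\le0$, with the following properties.*

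**(a)** *For every $l$, $\ \mathcal N_l(t)\le C_lk^le^{\mu_kt}$.*

**(b)** *The interface satisfies*
$$\big|k\,(R(t,r_0,z)-r_0)-\varepsilon e^{\mu_kt}\cos kz\big|\le\tfrac14\varepsilon e^{2\mu_kt}.$$

**(c)** *Suppose that $\rho$, $p/\rho$ and $B/r$ are $C^\infty$ functions of $r^2\in[0,r_0^2]$, and that $\rho$ vanishes to finite order at $r_0$. Then the solution is $C^\infty$ up to the interface, and every $C^l$ norm of $(\phi,\psi,w)$ on the closed reference cylinder is $O(e^{\mu_kt})$.*

Starting at a very negative time, we obtain arbitrarily small perturbations that displace the interface by a fixed amount. An example for (c) is $\gamma=5/3$, $\rho=(r_0^2-r^2)^3$.

For the next result, $f\asymp g$ means $c\,g\le f\le C\,g$. Consider the edge condition

$$-p'\asymp(r_0-r)^{\beta-1}\ \text{ near }r_0,\qquad 0<\alpha:=\frac{\beta(\gamma-1)}{\gamma}<1. \tag{P}$$

It covers the whole range in which [1] proves linear ill-posedness. For every $\gamma>1$ it includes the uniform-current pinch $p=p(0)(1-r^2/r_0^2)$.

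**Theorem 2 (nonlinear ill-posedness).** *Under* (P), *we have $\mu_k\ge ck^{(1-\alpha)/2}$, and the constants $\varepsilon$ and $C_l$ in Theorem 1(a),(b) can be chosen independent of $k$. Hence, with $T_k=k^{-(1-\alpha)/4}\to0$, the $k$-th solution satisfies*

$$\mathcal N_l(-T_k)\to0\quad\text{for every }l,\qquad\text{but}\qquad\sup_z|R_z(0,r_0,z)|\ge\varepsilon/3 .$$

*Moreover, $\|R(0,r_0,\cdot)-r_0\|_{H^s}\to\infty$ for every $s>1$.*

Finally, the sufficient condition of [1] for bounded growth rates is also necessary. Let $\mu_{m,k}\geq0$ be the variational growth rate of [1], recalled in Section 7. Put $M=\gamma p+B^2$, $\Gamma=\gamma pB^2/M$ and

$$\mathsf M_m(r)=\frac1{\rho r^2}\begin{pmatrix}2rp'+m^2B^2+4\Gamma&2m\Gamma\\2m\Gamma&m^2\Gamma\end{pmatrix}.$$

**Proposition 3.** *For every $m$,*
$$\sup_k\mu_{m,k}^2=\lim_{k\to\infty}\mu_{m,k}^2=\sup_{0<r<r_0}\big(-\lambda_{\min}(\mathsf M_m(r))\big)_+ .$$
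*Also, $\sup_{m,k}\mu_{m,k}<\infty$ if and only if $|p'|\le C\rho$ near $r_0$. When this condition fails, no estimate $\mathcal N_l(T)\le C\mathcal N_l(0)$ with $T>0$ holds for all small nonlinear solutions.*

Theorems 1 and 2 are the main contributions. Theorem 1 needs none of the four hypotheses of [2] listed above, and Theorem 2 concerns the case of infinite spectral abscissa. Proposition 3 is elementary and is a rigorous form of the short-wavelength analysis used in physics.

The nonlinear solutions are all axisymmetric; I make no nonlinear claim about modes with $m\neq0$. The norms $\mathcal N_l$ contain no radial derivative of $w$, because under (P) the linear mode already has $w$ of size $(r_0-r)^\alpha$.

**Method.** We sum a series in $e^{n\mu t+ijkz}$ with $|j|\le n$. Such series go back to Lyapunov and are used in [2, 4, 5]. Solving by a fixed point in a Wiener algebra follows Duchon and Robert [3]. Three points are specific to this problem.

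1. In the coordinates (1.2) there is no radial transport, so radial analyticity is not needed.
2. No higher harmonic of a principal mode is resonant. A single Jacobi–Riccati substitution removes the destabilizing potential for all of them.
3. The impedance of the radial equation is monotone. With an Agmon-type weight, this gives estimates that lose no power of $n$, however fast the density vanishes.

## 2. Reduction

Integrating the equilibrium equation gives $r^2B^2=4\int_0^rr'p(r')\,dr'-2r^2p$. So $B(r_0)\ne0$ and $M\asymp1$. The functions $B/r$ and $p'/r$ are continuous on $[0,r_0)$. Define

$$W=-\frac{2p'}r-\frac{4\gamma pB^2}{r^2M},\qquad h=\exp\int_0^r\frac{2B^2}{r'M}\,dr',\qquad\tilde\rho(r)=\rho(\max(r,r_1)).$$

Then $h\asymp1$, and $\tilde\rho\asymp\rho$ is nonincreasing. Near $r_0$, the ratio $|p'|/\rho$ is a constant multiple of $-(p^{1-1/\gamma})'$. Therefore

$$\int_0^{r_0}|W|/\rho\,dr<\infty. \tag{2.1}$$

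As observed in [1], $W>0$ somewhere: at an interior maximum of $r^{2\gamma}p$ we have $W=4\gamma^2p^2/(r^2M)$.

Put $\chi=r\phi_r$, $q=(1+\psi)(1+\chi)$, and

$$\Phi=\frac{N^{\gamma-1}-1}{\gamma-1}=\psi-2\phi+Q(\phi,\psi),\qquad\Pi=\gamma p\Phi+B^2\psi .$$

Here $Q$ is a convergent power series with no constant or linear terms. Consider the system

$$
\begin{aligned}
&\Pi=M\psi-2\gamma p\phi+\gamma pQ,\\
&q_t+(wq)_z=0,\\
&Dw+R_zD^2R+\Pi_z/\rho=0,\\
&\rho R_rD^2R+\Pi_r+2p'\phi+2B^2\psi/r=p'Q,\qquad\Pi|_{r=r_0}=0.
\end{aligned}\tag{2.2}
$$

**Lemma 4.** *A small solution of (2.2) for which the fields (1.2) have classical regularity solves the plasma–vacuum problem.*

*Proof.* In the coordinates $(t,r,z)$ the material derivative is $D$. Since $\varrho RR_r=\rho rq$, the continuity equation is the second line of (2.2). The induction equation then says $D(H_\theta/(\varrho R))=0$, which holds because $H_\theta/(\varrho R)=B/(\rho r)$.

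The Lorentz force is $-\nabla(I^2)/(2R^2)$, where $I=rB(1+\psi)$. For $\partial\in\{\partial_r,\partial_z\}$, the identity $(r^2B^2)'=-2r^2p'$ gives

$$\frac1N\Big(\partial(pN^\gamma)+\frac{\partial I^2}{2R^2}\Big)=\gamma p\,\partial\Phi+B^2\partial\psi+\big((\gamma-1)\Phi-\psi\big)\partial p .$$

For $\partial=\partial_z$ this equals $\Pi_z$. For $\partial=\partial_r$ it equals $\Pi_r+p'(\psi-\Phi)+2B^2\psi/r$. Thus the last two equations of (2.2) are the scalar products of the momentum equation with $R_ze_r+e_z$ and $R_re_r$, divided by $N$.

At $r=r_0$, the condition $\Pi=0$ gives $\psi=0$. Hence $H=\hat H$ and $\varrho=0$ on the interface. The kinematic condition is built into (1.2). ∎

### The radial equation

Given $k,\mu>0$, rescale by

$$\tau=\mu t,\quad\zeta=kz,\quad L=k/\mu,\quad v=Lw,\quad X=kr(e^\phi-1),\quad\mathcal D=\partial_\tau+v\partial_\zeta .$$

On series in $e^{n\tau+ij\zeta}$ with $n\ge1$, let $\partial_\tau^{-1}$ denote division by $n$. The equations in (2.2) become

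$$
\begin{aligned}
\Pi-M\psi+2\gamma p\phi&=\gamma pf_0,\\
\chi+\psi+\partial_\tau^{-1}v_\zeta&=f_1,\\
v_\tau+L^2\Pi_\zeta/\rho&=f_2,\\
\rho\mu^2r\phi_{\tau\tau}+\Pi_r+2p'\phi+2B^2\psi/r&=p'f_0+\rho\mu^2f_3/k,
\end{aligned}\tag{2.3}
$$

where

$$
\begin{aligned}
f_0&=Q(\phi,\psi),& f_1&=-\psi\chi-\partial_\tau^{-1}\partial_\zeta\big(v(\psi+\chi+\psi\chi)\big),\\
f_2&=-vv_\zeta-X_\zeta\mathcal D^2X,& f_3&=kr\phi_{\tau\tau}-e^\phi(1+\chi)\mathcal D^2X .
\end{aligned}\tag{2.4}
$$

Regard the $f_i$ as given and take the coefficient of $e^{n\tau+ij\zeta}$. The first three lines of (2.3) give

$$\psi=\frac{\Pi+2\gamma p\phi-\gamma pf_0}{M},\qquad v=\frac{f_2-ijL^2\Pi/\rho}{n},\qquad\chi=f_1-\psi-\frac{ij}{n}v. \tag{2.5}$$

Put $\lambda=n\mu$, $\kappa=jk$, $U=r^2\phi/h$ and $P=h\Pi$. The relation $\chi=r\phi'$ and the last line of (2.3) become

$$U'=-aP+F,\qquad P'=-(b-V)U+G, \tag{2.6}$$

with coefficients

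$$a=\frac r{h^2}\Big(\frac1M+\frac{\kappa^2}{\rho\lambda^2}\Big),\qquad b=\frac{h^2\rho\lambda^2}{r},\qquad V=\frac{h^2W}{r}$$

and sources

$$F=\frac rh\Big(f_1+\frac{\gamma p}Mf_0-\frac{ij}{n^2}f_2\Big),\qquad G=h\Big(\frac{\rho\mu^2}kf_3-\frac{rW}2f_0\Big). \tag{2.7}$$

The boundary conditions are $U(0)=0$ and $P(r_0)=0$.

## 3. The principal sausage mode

For any $\lambda>0$ and real $\kappa$, the *outer solution* of the homogeneous system (2.6) is the one with $U(r_0)=1$ and $P(r_0)=0$. It is determined by

$$U(r)=1+\int_r^{r_0}\Big(\int_r^{r'}a\Big)(b-V)(r')\,U(r')\,dr',\qquad P(r)=\int_r^{r_0}(b-V)U. \tag{3.1}$$

The Volterra kernel is bounded by $C(1+|W|/\rho)(r')$, locally uniformly in $(\lambda,\kappa)$. By (2.1), there is a unique solution $U=U_{\lambda,\kappa}\in C[0,r_0]$, and it depends continuously on the parameters.

From (3.1), $P=o(\rho)$ at $r_0$ and $P=O(|\log r|)$ at $0$. If $U(0)=0$, then $U=O(r^2|\log r|)$. It follows that $P$ is bounded and $U=O(r^2)$.

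**Lemma 5.** *For each $k\ge1$ there is a largest $\lambda=\mu_k>0$ with $U_{\lambda,k}(0)=0$. It has the following properties.*

1. *$\mu_1\le\mu_k\le k\mu_1$.*
2. *$U_{\sqrt2\mu_k,\sqrt2k}>0$ on $[0,r_0]$.*
3. *If $\sup W/\rho=\infty$, then $\mu_k\to\infty$. Under* (P), *$\mu_k^2\ge ck^{1-\alpha}$.*

*Proof.* For Lipschitz $g$ with $g(0)=0$ and $g'=O(r)$, put

$$\mathcal E_{\lambda,\kappa}[g]=\int_0^{r_0}\Big(\frac{g'^2}a+(b-V)g^2\Big)dr.$$

We claim that $U_{\lambda,\kappa}>0$ on $[0,r_0]$ if and only if $\mathcal E_{\lambda,\kappa}[g]>0$ for all $g\ne0$. If $U>0$, integration by parts gives $\mathcal E[g]=\int U^2((g/U)')^2/a$, which is positive for $g\neq0$ because $g(0)=0$. If instead $U$ has a largest zero $r_*\ge0$, then $g=U\mathbf 1_{[r_*,r_0]}$ gives $\mathcal E[g]=-\int_{r_*}^{r_0}(UP)'=0$. This proves the claim.

The form increases with $\lambda$ and decreases with $|\kappa|$. So the set of $\lambda$ for which $U_{\lambda,k}>0$ on $[0,r_0]$ is open, and it contains every number larger than one of its elements. It omits small $\lambda$: take $g$ supported where $W>0$.

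It contains all large $\lambda$. Indeed, for $\lambda\ge k$ we have $1/a\ge c\tilde\rho$, so the monotonicity of $\tilde\rho$ gives $\sup\rho g^2\le C\int g'^2/a$. By (2.1), the part of $\int Vg^2$ over a small fixed neighbourhood of $r_0$ is at most $\frac12\int g'^2/a$. Outside this neighbourhood, $V<b$ for large $\lambda$.

The set is therefore $(\mu_k,\infty)$ for some $\mu_k>0$. By continuity, $\mathcal E_{\mu_k,k}\ge0$, and $U_{\mu_k,k}\ge0$ has a zero. At an interior zero we would have $U=P=0$, which is impossible. Hence $U_{\mu_k,k}(0)=0$.

The coefficient $a$ depends on $(\lambda,\kappa)$ only through $\kappa/\lambda$. Thus

$$\mathcal E_{d\lambda,d\kappa}[g]>\mathcal E_{\lambda,\kappa}[g]\qquad(d>1,\ g\ne0).$$

This gives (2) and $\mu_k\le k\mu_1$. Monotonicity in $\kappa$ gives $\mu_k\ge\mu_1$.

If $\lambda^2<\sup W/\rho$, choose $g$ compactly supported where $V>b$. Then $\mathcal E_{\lambda,k}[g]<0$ for large $k$, so $\mu_k>\lambda$.

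Under (P), put $x=r_0-r$. Near $x=0$ we have $\rho\asymp x^{\beta/\gamma}$ and $W/\rho\asymp x^{\alpha-1}$. For large $k$, a fixed bump function of $kx$ supported in $[1,2]$ gives

$$\mathcal E_{\lambda,k}[g]\le k^{-1-\beta/\gamma}\big(C\lambda^2-ck^{1-\alpha}\big).$$

This proves (3). ∎

## 4. Estimates for all harmonics

Fix $k$ and $\mu=\mu_k$.

**Convention.** Constants never depend on $(n,j)$. In general they may depend on $k$. In the *uniform case*, meaning that (P) holds and $k$ is large, they do not depend on $k$ either.

For $n\ge1$ and $|j|\le n$, with $\lambda=n\mu$ and $\kappa=jk$, define

$$\nu=|\kappa|+\lambda\sqrt{\tilde\rho},\qquad Z=\frac{\lambda^2\tilde\rho}{r\nu},\qquad s(r)=\int_r^{r_0}\nu,\qquad\bar\nu=\nu(0).$$

We write $a_1,b_1,\nu_1,Z_1$ for the values at $(n,j)=(1,1)$. The definitions and Lemma 5(1) give

$$
\begin{gathered}
a\asymp\nu/Z,\qquad b\asymp\nu Z,\qquad\nu\le Ckn,\qquad\nu_1\asymp k,\qquad\bar\nu\ge c,\\
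a\le a_1,\qquad b=n^2b_1,\qquad Z\ge Z_1.
\end{gathered}\tag{4.1}
$$

The function $rZ$ is nonincreasing. Both $rZ$ and $\nu$ are constant on $(0,r_1]$.

Call a weight $\mathfrak m=\nu+\mathfrak m_0$ *admissible* if $\mathfrak m_0\ge0$, $\int_0^{r_0}\mathfrak m_0\le C$, and $\mathfrak m_0\le C$ on $[0,r_1]$. For such a weight, our aim is to pass from

$$|F|+|G|/Z\le r\,\mathfrak m\,e^{-\delta s} \tag{4.2}$$

to

$$|U|\le Cr\min(1,\bar\nu r)\,e^{-\delta s},\qquad|P|\le CrZ\,e^{-\delta s}. \tag{4.3}$$

We will use an elementary comparison principle: a function that starts at or below a nondecreasing barrier, and is nonincreasing wherever it exceeds the barrier, never exceeds it.

**Lemma 6 (positive coefficients).** *Let $\hat a,\hat b$ be continuous on $(0,r_0)$, with $\hat aZ/\nu$ and $\hat b/(\nu Z)$ taking values in $[K^{-1},K]$. Let $0<\delta\le1/(2K^2)$. If (4.2) holds, then*

$$U'=-\hat aP+F,\qquad P'=-\hat bU+G,\qquad U(0)=P(r_0)=0$$

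*has a unique solution, and this solution satisfies (4.3).*

*Proof.* Write $\|(U,P)\|=|U|+|P|/Z$. Volterra iteration gives homogeneous solutions $Y_o=(U_o,P_o)$ and $Y_i=(U_i,P_i)$ with $Y_o(r_0)=(1,0)$ and $Y_i(0)=(0,-1)$. They satisfy

$$U_o\ge1,\quad U_o'\le0,\quad P_o\ge0,\qquad U_i\ge0,\quad P_i\le-1 .$$

These signs imply uniqueness.

The two ratios satisfy the Riccati equations

$$-(P_o/U_o)'=\hat b-\hat a(P_o/U_o)^2,\qquad(U_i/|P_i|)'=\hat a-\hat b(U_i/|P_i|)^2 .$$

Since $Z$ is nonincreasing, the comparison principle applies, going inward for the first ratio and outward for the second. It gives

$$P_o\le KZU_o,\qquad ZU_i\le K|P_i| .$$

Hence $\|Y_o\|\asymp U_o$ and $\|Y_i\|\asymp|P_i|/Z$, and

$$|\det(Y_o,Y_i)|\ge U_o|P_i|\ge cZ\|Y_o\|\|Y_i\| .$$

Put $\Lambda=Z^{1/2}U_i+KZ^{-1/2}|P_i|$, so that $\Lambda\asymp Z^{1/2}\|Y_i\|$. Then

$$\Lambda'=\frac{Z'}{2Z}\big(Z^{1/2}U_i-KZ^{-1/2}|P_i|\big)+Z^{1/2}\hat a|P_i|+KZ^{-1/2}\hat bU_i\ge K^{-2}\nu\Lambda,$$

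because the first term is nonnegative. Let $\Delta=|s(r)-s(r')|$. Since $U_o$ and $rZ$ are nonincreasing,

$$\frac{\|Y_o(r)\|}{\|Y_o(r')\|}\le C\quad(r'<r),\qquad\frac{\|Y_i(r)\|}{\|Y_i(r')\|}\le C\Big(\frac r{r'}\Big)^{1/2}e^{-2\delta\Delta}\quad(r'>r).$$

Decompose $(F,G)=c_oY_o+c_iY_i$. The determinant bound gives $|c_o|\|Y_o\|+|c_i|\|Y_i\|\le C\|(F,G)\|$. So

$$Y=(U,P)=Y_o\int_0^rc_o-Y_i\int_r^{r_0}c_i$$

is well defined, solves the differential equations, and satisfies

$$\frac{e^{\delta s(r)}}r\|Y(r)\|\le C\int_0^re^{-\delta\Delta}\mathfrak m\,dr'+C\int_r^{r_0}\Big(\frac{r'}r\Big)^{1/2}e^{-\delta\Delta}\mathfrak m\,dr'.$$

Because $\nu=\bar\nu$ on $[0,r_1]$, we have $r'/r\le C(1+\Delta/(\bar\nu r))$ for $r'>r$. Also $\nu\,dr'=|d\Delta|$ and $\int\mathfrak m_0\le C$. Therefore

$$\|Y(r)\|\le Cr\big(1+(\bar\nu r)^{-1/2}\big)e^{-\delta s(r)}. \tag{4.4}$$

This gives both boundary conditions. It also gives (4.3) for $r\ge r_2:=\min(r_1,1/\bar\nu)$.

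On $(0,r_2]$, the function $rZ$ equals a constant $Z_0$. There we also have $e^{-\delta s}\asymp e_0:=e^{-\delta s(0)}$ and $\mathfrak m\le C\bar\nu$. By (4.4),

$$|P'|\le C\bar\nu Z_0e_0(\bar\nu r)^{-1/2}.$$

Integrating from $r_2$ gives $|P|\le CZ_0e_0$. Then $|U'|\le C\bar\nu re_0$, and integrating from $0$ completes the proof of (4.3). ∎

The next lemma removes the potential $V$, which need not be bounded by any multiple of $b$.

**Lemma 7.** *There is a real function $S\in C^1(0,r_0)$ with $|S|\le CZ_1$ and $\int a_1|S|\le C$ such that, for all $n\ge2$ and $|j|\le n$,*

$$b/4\le b-V+S'-aS^2\le Cb. \tag{4.5}$$

*Proof.* Let $S_2=P/U$ for the outer solution with parameters $(\sqrt2\mu,\sqrt2k)$. By Lemma 5(2) it is finite on $(0,r_0]$. It satisfies $S_2'=V-2b_1+a_1S_2^2$. We take $S=\eta S_2$ for a cutoff $0\le\eta\le1$. Then

$$b-V+S'-aS^2=b-2\eta b_1-(1-\eta)V+\eta'S_2+\eta(a_1-\eta a)S_2^2 .$$

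We have $a\le a_1$, $b\ge4b_1$, $a_1Z_1^2\asymp b_1$ and $a_1Z_1\asymp k$. So it suffices to arrange

$$|S_2|\le CZ_1\ \text{ on }\operatorname{supp}\eta,\qquad k\int\eta\le C,\qquad|(1-\eta)V|\le\frac{b_1}2,\qquad|\eta'S_2|\le\frac{b_1}2. \tag{4.6}$$

For fixed $k$, take $\eta\equiv1$. This works because $Z_1\asymp\rho/r$, while $S_2=O(\rho)$ at $r_0$ and $S_2=O(|\log r|)$ at $0$.

Now consider the uniform case. Put $x=r_0-r$ and $y=kx$, and fix a small $x_0>0$. For $x\le2x_0$, Lemma 5(3) gives

$$a_1\asymp k/Z_1,\qquad b_1\asymp kZ_1,\qquad0<V\le CkZ_1y^{\alpha-1}. \tag{4.7}$$

On $\{y\le T\}$, the kernel in (3.1) is then dominated by a function of $r'$ with integral at most $CT(T+T^\alpha)$. Thus, for both parameter pairs $(\mu,k)$ and $(\sqrt2\mu,\sqrt2k)$,

$$|U|+|P|/Z_1\le C_T\quad(y\le T),\qquad U\ge\tfrac12\quad(y\le y_0), \tag{4.8}$$

where $y_0>0$ is independent of $k$.

We claim that $|S_2|\le CZ_1$ for $x\le x_0$. For $y\le y_0$ this follows from (4.8). By (4.7),

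$$dS_2/dy\le CZ_1-cS_2^2/Z_1 ,$$

so the comparison principle gives the upper bound $S_2\le CZ_1$.

For the lower bound, let $y_*\ge y_0$. On $[y_*,y_*+1]$ the function $Z_1$ varies by a bounded factor, since $\rho\asymp x^{\beta/\gamma}$. Suppose $S_2(y_*)\le-C_*Z_1(y_*)$ with $C_*$ large. Then $dS_2/dy\le-c'S_2^2/Z_1(y_*)$ on this interval, so $S_2$ reaches $-\infty$ before $y_*+1$. This is a contradiction, and the claim follows.

Take $\eta=1$ for $y\le T$ and $\eta=0$ for $y\ge2T$, with $|\eta'|\le2k/T$. Then

$$|\eta'S_2|\le Cb_1/T,\qquad|(1-\eta)V|\le C(T^{\alpha-1}+\mu^{-2})\,b_1 ,$$

where the term $\mu^{-2}$ accounts for the region $x\geq x_0$. Fix $T$ large. Then (4.6) holds for all large $k$. ∎

**Proposition 8.** *There is $\delta>0$, independent of $k$ in the uniform case, with the following properties.*

1. *For $n\ge2$ and $|j|\le n$, if (4.2) holds, then (2.6) has a solution satisfying (4.3). It depends linearly on $(F,G)$.*
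2. *The outer solution for $(\mu,k)$ satisfies (4.3) with $(n,j)=(1,1)$.*

*Proof.* (1) Put $J=\exp\int_r^{r_0}aS$. By Lemma 7, $J\asymp1$. The substitution $U=J\hat U$, $P=SU+\hat P/J$ turns (2.6) into

$$\hat U'=-aJ^{-2}\hat P+F/J,\qquad\hat P'=-J^2(b-V+S'-aS^2)\hat U+J(G-SF).$$

By (4.1) and (4.5), Lemma 6 applies with $K$ independent of $(n,j)$. Since $|S|\le CZ$, the substitution preserves (4.2) and (4.3) up to constants.

(2) For fixed $k$, this follows from the endpoint behaviour found after (3.1). In the uniform case, the outer solution solves the problem of Lemma 6 with

$$\hat a=a_1,\qquad\hat b=b_1-(1-\eta)V,\qquad F=0,\qquad G=\eta VU.$$

By (4.7) and (4.8), $|G|/Z_1\le C\eta ky^{\alpha-1}$. This function has bounded integral, and on its support $r>r_1$ and $s\le C$. So (4.2) holds with an admissible weight, and Lemma 6 gives (4.3). ∎

## 5. Convergence of the series

Consider series

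$$f=\sum_{n\ge1}\sum_{|j|\le n}f_{n,j}(r)\,e^{n\tau+ij\zeta},\qquad f_{n,j}\in C[0,r_0],\qquad f_{n,-j}=\overline{f_{n,j}} .$$

With $\delta$ from Proposition 8, define

$$\omega_{n,j}=1+\nu_{n,j}+ke^{-\delta k(r_0-r)},$$

$$\|f\|_l=\sum n^l\sup_r e^{\delta s_{n,j}}|f_{n,j}|,\qquad\|f\|_*=\sum kn^2\sup_r\frac{e^{\delta s_{n,j}}|f_{n,j}|}{\omega_{n,j}} .$$

The weight $\omega+|W|/\rho$ is admissible by (2.1). Since $|j|k\le\omega\le Ckn$ and $|j|\le n$,

$$\|f\|_1\le C\|f\|_*,\qquad\|\partial_\tau^{-1}\partial_\zeta f\|_*\le\|f\|_1,\qquad\|f_\tau\|_l,\ \|f_\zeta\|_l\le\|f\|_{l+1}. \tag{5.1}$$

**Lemma 9.** *Each of the norms $\|\cdot\|_0$, $\|\cdot\|_1$, $\|\cdot\|_*$ satisfies $\|fg\|\le C\|f\|\|g\|$.*

*Proof.* Let $(n,j)=(n',j')+(n'',j'')$, where by symmetry $n'\ge n''$. In this proof primes label the two modes. We have

$$d:=s'+s''-s=(|j'|+|j''|-|j|)\,k(r_0-r)\ge0 .$$

This proves the claim for $\|\cdot\|_0$ and $\|\cdot\|_1$.

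For $\|\cdot\|_*$, use $n\le2n'$ and $\omega''\le Ckn''$. It then suffices to show $\omega'e^{-\delta d}\le Cn''\omega$. Now $\omega'\le\omega+|j''|k$. If $j\ne0$, then $|j''|k\le n''\omega$. If $j=0$ and $j''\ne0$, then $|j''|ke^{-\delta d}\le n''ke^{-\delta k(r_0-r)}\le n''\omega$. ∎

For $\Xi=(\phi,\chi,\psi,v)$ and $\mathbf f=(f_0,f_1,f_2,f_3)$, define the Banach norms

$$
\begin{aligned}
\|\Xi\|&=\|\phi\|_*+\|\chi\|_*+\|\psi\|_*+\|kr\phi\|_2+\|Lr\psi\|_1+\|v\|_1,\\
\|\mathbf f\|'&=\|f_0\|_*+\|L^2r^2f_0\|_1+\|f_1\|_*+\|f_2\|_0+\|f_3\|_0 .
\end{aligned}
$$

For now $\chi$ is an independent unknown.

**Lemma 10.** *On a ball $\|\Xi\|\le c$, formula (2.4) defines a map $\mathbf f(\Xi)$ whose values contain only modes with $n\ge2$. It satisfies $\mathbf f(0)=0$ and*

$$\|\mathbf f(\Xi)-\mathbf f(\tilde\Xi)\|'\le C(\|\Xi\|+\|\tilde\Xi\|)\,\|\Xi-\tilde\Xi\| .$$

*Proof.* The expressions (2.4) have no constant or linear terms. So it is enough to show that they are norm-convergent power series in $\Xi$.

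For $X$, use $(n_1+\dots+n_d)^2\le d\sum n_i^2$, and in the $i$-th term attach the factor $kr$ to the $i$-th function. This gives

$$\|kr\phi_1\cdots\phi_d\|_2\le d\sum_i\|kr\phi_i\|_2\prod_{i'\ne i}\|\phi_{i'}\|_0 .$$

Hence $X$ is a convergent power series in $\|\cdot\|_2$. By (5.1) and Lemma 9, the same is true of $\mathcal DX$ in $\|\cdot\|_1$, and of $\mathcal D^2X$, $f_2$ and $f_3$ in $\|\cdot\|_0$. The same two facts handle $f_0$ and $f_1$ in $\|\cdot\|_*$.

Finally, each monomial of $Q$ has at least two factors. To estimate $\|L^2r^2f_0\|_1$, attach $Lr$ to two of them and use $\|Lr\phi\|_1\le\mu_1^{-1}\|kr\phi\|_2$. ∎

**Lemma 11.** *There is a linear operator $\mathcal G$, defined on sources with modes $n\ge2$, such that $\Xi=\mathcal G\mathbf f$ solves (2.3) with $\chi=r\phi_r$ and $\Pi|_{r_0}=0$, and $\|\mathcal G\mathbf f\|\le C\|\mathbf f\|'$.*

*There is also a solution $\Xi_1$ of the same problem with $\mathbf f=0$, containing only the modes $(1,\pm1)$, such that $\|\Xi_1\|\le C$ and $kr\phi|_{r_0}=e^\tau\cos\zeta$.*

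*Proof.* Fix $(n,j)$. Let $A_{n,j}$ be its contribution to $\|\mathbf f\|'$, and put $E=A_{n,j}e^{-\delta s}/(kn^2)$. The coefficients of the sources satisfy

$$|f_0|,|f_1|\le\omega E,\qquad|f_2|,|f_3|\le kn^2E,\qquad(1+Lr)^2|f_0|\le CknE .$$

By (2.7), $|F|\le Cr\omega E$. Since $1/Z\asymp r\nu/(\rho n^2\mu^2)$,

$$\frac{|G|}Z\le Cr\nu E+C\,\frac{|W|}\rho\,\frac{\nu r^2|f_0|}{n^2\mu^2}.$$

For $r\ge r_1$, use $\nu\le Ckn$ and $L^2r^2|f_0|\le CknE$. The last term is then at most $Cr(|W|/\rho)E$. For $r\le r_1$, use $|W|/\rho\le C$ and $r|f_0|\le C\mu nE$. The last term is then at most $Cr\nu E$.

Thus (4.2) holds, up to the factor $CA_{n,j}/(kn^2)$, with $\mathfrak m=\omega+|W|/\rho$. Proposition 8 gives

$$|r\phi|\le CE,\qquad|\phi|\le C\omega E,\qquad|\Pi|\le C\frac{\rho\lambda^2}\nu E\le C\lambda\sqrt\rho\,E .$$

Insert these bounds in (2.5), and use $L\lambda=kn$, $L\le Ck$ and $|j|k\le\nu$. We get

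$$|\psi|\le C\omega E,\qquad Lr|\psi|\le CknE,\qquad|v|\le CknE,\qquad|\chi|\le C\omega E .$$

So this mode contributes at most $CA_{n,j}$ to $\|\Xi\|$. Summing over $(n,j)$ gives the bound on $\mathcal G$.

The coefficients are continuous at both ends. At $0$, the derivative $P'$ is bounded, so $P$, $U'/r$ and $U/r^2$ have limits. Near $r_0$ we have $P'=O(\rho+|W|)$, so $\Pi/\rho\to0$ by (2.1) and the monotonicity of $\rho$. The reality condition is preserved because (2.6) has real coefficients.

For $\Xi_1$, multiply the outer solution for $(\mu,k)$ by $r_0/(2kh(r_0))$. By Proposition 8(2), the same estimates apply with $E=e^{-\delta s}/k$. ∎

By Lemmas 10 and 11, for small $\varepsilon_0>0$ the map

$$\Xi\mapsto\varepsilon_0\Xi_1+\mathcal G\mathbf f(\Xi)$$

is a contraction of a ball of radius $C\varepsilon_0$. Its fixed point solves (2.3)–(2.4) coefficientwise, with $\chi=r\phi_r$ and $\Pi|_{r_0}=0$. Moreover,

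$$\|\Xi-\varepsilon_0\Xi_1\|\le C\varepsilon_0^2,\qquad\Xi-\varepsilon_0\Xi_1\text{ contains only modes with }n\ge2. \tag{5.2}$$

For $\tau<0$, these series and all their $(\tau,\zeta)$-derivatives converge uniformly in $(r,\zeta)$.

## 6. Regularity and proofs of the theorems

Put $\sigma=r^2$. Let $\mathcal W_l$ be the space of series with constant coefficients, with norm $\sum n^l|f_{n,j}|$. A translation $\tau\mapsto\tau-\tau_0$ multiplies $f_{n,j}$ by $e^{-n\tau_0}$.

Say that a series is *of class $C^l$* on a $\sigma$-interval if, after every such translation with $\tau_0>0$, it is a $C^l$ map from that interval into $\mathcal W_0$. We also allow the addition of a $C^l$ function of $\sigma$ alone. This class is preserved by $\partial_\tau$, $\partial_\zeta$, products and convergent power series. By construction, $\phi$, $N$ and $v$ are of class $C^0$ on $[0,r_0^2]$.

**Lemma 12.** *For small $\varepsilon_0$, the series $\phi$, $N$ and $v$ are of class $C^1$ on $[0,r_0^2)$. Under the hypotheses of Theorem 1(c), they are of class $C^l$ on $[0,r_0^2]$ for every $l$.*

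*Proof.* Assume they are of class $C^l$; we show that they are of class $C^{l+1}$. In the general case we take only $l=0$ and work on $[0,r_0^2)$, where $p$, $\rho$, $B^2$ and $h$ are $C^1$ in $\sigma$.

*Step 1.* We have $q=1-\partial_\tau^{-1}\partial_\zeta(vq)$, and $\partial_\tau^{-1}\partial_\zeta$ has norm at most one on $\mathcal W_0$. By a Neumann series, $q$ is an analytic function of $v$ and has the same class as $v$. Hence $\psi=Ne^{2\phi}-1$ and $\chi=q/(1+\psi)-1$ are of class $C^l$.

*Step 2.* The first and last equations of (2.2) give

$$2(h\Pi)_\sigma=\rho h\Big(\frac W\rho\big(\phi-\tfrac12Q\big)-e^\phi(1+\chi)D^2e^\phi\Big).$$

The bracket is of class $C^l$. In case (c) this uses the smoothness of $W/\rho$, which follows from $p_\sigma/\rho=\frac\gamma{\gamma-1}(p/\rho)_\sigma$. So $\Pi/\rho$ is of class $C^{l+1}$ for $\sigma<r_0^2$.

In case (c) this extends to the endpoint. Put $x=r_0^2-\sigma$, so that $\rho$ is $x^d$ times a positive smooth function, and recall that $\Pi=0$ at $x=0$. For $g\in C^l$,

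$$\frac{d}{dx}\Big(x^{-d}\int_0^xx'^dg(x')\,dx'\Big)=g(x)-d\int_0^1\vartheta^dg(\vartheta x)\,d\vartheta\in C^l .$$

*Step 3.* Put $g_0=L^2\Pi_\zeta/\rho$ and

$$(g_1,g_2,g_3,g_4)=X_\zeta\,(X_{\tau\tau},\,2X_{\tau\zeta},\,X_{\zeta\zeta},\,X_\zeta).$$

Each of $g_1,\dots,g_4$ is a constant multiple of $\sigma$ times a product of $(\tau,\zeta)$-derivatives of $e^\phi$. Since $2\sigma\phi_\sigma=\chi$, they are of class $C^{l+1}$. So is $g_0$, by Step 2. The third equation of (2.3) reads

$$v=-\partial_\tau^{-1}\big(g_0+g_1+g_2v+g_3v^2+g_4v_\tau+(1+g_4)vv_\zeta\big).$$

For small $g_i\in\mathcal W_0$, this equation has a unique small solution in $\mathcal W_1$, and it depends analytically on the $g_i$. Our $g_i$ and $v$ are $O(\varepsilon_0)$ in these norms; for $g_0$, use $g_0=f_2-v_\tau$. Translations only decrease the norms. Hence $v$ is of class $C^{l+1}$, and by Step 1 so is $q$.

*Step 4.* The series $B^2e^{2\phi}$ has $\sigma$-derivative $\big((B^2)_\sigma+\chi B^2/\sigma\big)e^{2\phi}$, so it is of class $C^{l+1}$. In the identity

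$$\Pi=\frac{\gamma p}{\gamma-1}(N^{\gamma-1}-1)+B^2e^{2\phi}N-B^2,$$

the $N$-derivative of the right side is $M+O(\varepsilon_0)$, which is invertible. By the implicit function theorem, $N$ is of class $C^{l+1}$.

Finally, $(\sigma e^{2\phi})_\sigma=q/N$. Thus $e^{2\phi}=\int_0^1(q/N)(\vartheta\sigma)\,d\vartheta$, and $\phi$ is of class $C^{l+1}$. ∎

**Proof of Theorem 1.** The equations are autonomous, so we may evaluate the series at $\tau=\mu t-1$ for $t\le0$. Put $\varepsilon=\varepsilon_0/e$.

Let $\mathbf x\in\mathbb R^2$ with $|\mathbf x|=r$. The coordinate map is $(\mathbf x,z)\mapsto(e^\phi\mathbf x,z)$. For small $\varepsilon_0$ it is a $C^1$ diffeomorphism onto its image, because $R_r=e^\phi(1+\chi)>0$, and this image stays away from the wall. The fields are

$$\varrho=\rho N,\qquad u=(\mathbf x\,De^\phi,\ w),\qquad H=Ne^\phi\,Be_\theta .$$

By Lemma 12 they are $C^1$ inside the plasma, including on the axis. They are continuous up to the interface, which is smooth. By Lemma 4 they form a classical solution.

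Every mode has $n\ge1$, so each $(\tau,\zeta)$-derivative of $\Xi$ is bounded by $Ce^{\mu t}$. Since $\mu\le Ck$ and $|w|\le C|v|$, this gives (a). Together with Lemma 12, the same observation gives (c). By (5.2),

$$\big|X|_{r=r_0}-\varepsilon e^{\mu t}\cos kz\big|\le C\varepsilon^2e^{2\mu t}.$$

This gives (b) for small $\varepsilon$. ∎

**Proof of Theorem 2.** The lower bound on $\mu_k$ is Lemma 5(3). For large $k$ we are in the uniform case, so $\varepsilon$ and $C_l$ are independent of $k$. The finitely many remaining $k$ are covered by decreasing $\varepsilon$ and increasing $C_l$. Hence

$$\mathcal N_l(-T_k)\le C_lk^l\exp\big(-ck^{(1-\alpha)/4}\big)\to0 .$$

By (b), $R(0,r_0,0)-R(0,r_0,\pi/k)\ge3\varepsilon/(2k)$. So the slope has modulus at least $3\varepsilon/(2\pi)>\varepsilon/3$ somewhere. Also by (b), the coefficient of $\cos kz$ in $R(0,r_0,z)$ is at least $\varepsilon/(2k)$. The $H^s$ norm is therefore at least $c\varepsilon k^{s-1}$. ∎

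## 7. Proof of Proposition 3

In this section $(\xi,\eta,\zeta)$ are the radial, axial and azimuthal displacement amplitudes of [1]. The growth rate is defined by $\mu_{m,k}^2=(-\inf E_{m,k}/\mathcal J)_+$. After expanding the squares in the energy of [1] and dropping a common constant factor, we have $\mathcal J=\int\rho(\xi^2+\eta^2+\zeta^2)\,r\,dr$ and

$$E_{m,k}=\int_0^{r_0}\Big[\gamma p\Big(d+\frac{2\xi+m\zeta}r\Big)^2+B^2d^2+\frac{2p'}r\xi^2+\frac{m^2B^2}{r^2}(\xi^2+\eta^2)\Big]r\,dr+E^v .$$

Here $d=\xi'-\xi/r-k\eta$. The vacuum energy $E^v$ is nonnegative, and it can be taken to be zero when $\xi(r_0)=0$.

The minimum over $d$ of the first two terms is $\Gamma(2\xi+m\zeta)^2/r^2$. Hence

$$E_{m,k}\ge\int_0^{r_0}(\xi,\zeta)\,\mathsf M_m\,(\xi,\zeta)^{T}\rho\,r\,dr. \tag{7.1}$$

This gives the upper bound on $\mu_{m,k}$.

Conversely, fix $\xi,\zeta\in C_c^\infty(0,r_0)$ and choose $\eta$ so that $d$ is the minimizer. Then $\eta=O(1/k)$. As $k\to\infty$, $E_{m,k}$ tends to the right side of (7.1), and $\mathcal J\to\int\rho(\xi^2+\zeta^2)\,r\,dr$. Concentrating $(\xi,\zeta)$ near a point, along the lowest eigenvector of $\mathsf M_m$ there, proves the formula.

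We have $\mathsf M_m\ge\operatorname{diag}(2p'/(r\rho),0)$ and $\mathsf M_0=\operatorname{diag}(-W/\rho,0)$. Also $W+2p'/r=O(\rho)$, and $p'\le0$ near $r_0$. So the growth rates are bounded exactly when $|p'|\le C\rho$ near $r_0$.

If this condition fails, then $\mu_k\to\infty$ by Lemma 5(3). For the solutions of Theorem 1, $e^{-\mu_kt}\mathcal N_l(t)$ has a positive limit as $t\to-\infty$. Thus $\mathcal N_l(t)\to0$ while $\mathcal N_l(t+T)/\mathcal N_l(t)\to e^{\mu_kT}$, and this limit is unbounded in $k$. ∎
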